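\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\numberwithin{equation}{section}

\begin{document}
\title[Bernoulli free boundaries in the Heisenberg group]{Full regularity of the free boundary for minimizers of the one-phase Bernoulli functional in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary of every minimizer of
$$J(u,A):=\int_A\big(|\nabla_{\He}u|^2+\chi_{\{u>0\}}\big)$$
in the first Heisenberg group is a Euclidean $C^{1,1}$ surface, with no exceptional set and with a universal curvature bound. It is smooth away from its characteristic points, and such points do occur. Moreover, the nonzero global minimizers are exactly the half-plane solutions and the vertically monotone solutions.
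\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

This paper is about the shape of the free boundary in the one-phase Bernoulli problem for the sub-Laplacian of the first Heisenberg group.

In $\R^n$, Alt and Caffarelli \cite{AC} showed that minimizers of the Bernoulli functional are Lipschitz continuous, and that the free boundary is smooth outside a negligible set, which is empty if $n=2$. The monotonicity formula of Weiss \cite{W} reduces the study of this set to homogeneous minimizers. These are flat for $n=3,4$ by \cite{CJK,JS}, and for $n=5,6$ by the recent preprint \cite{O}, but not for $n=7$, see \cite{DJ}. For quasilinear energies, which lack a monotonicity formula, it has just been proved in \cite{DNY} that the singular set has codimension larger than two. We refer to \cite{V} for the classical theory.

In noncommutative groups, the literature concerns the solution rather than its free boundary. Ferrari and Valdinoci \cite{FV} obtained growth and density estimates in the Heisenberg group. Ferrari, Forcillo and Merlino \cite{FFM} proved the intrinsic Lipschitz continuity of almost minimizers in Carnot groups of step two, and \cite{FM} extends this to $p$-energies. Several obstacles stand in the way of going further. No Weiss formula is known, and the natural analogue of the Alt--Caffarelli--Friedman formula is false \cite{FF}. At characteristic points, Schauder estimates fail even in smooth domains \cite{J}. Finally, the parallel with minimal surfaces is discouraging, since area-minimizing surfaces in the first Heisenberg group may be merely Lipschitz \cite{R}.

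Our setting is the following. Let $\He$ be $\R^3$, with points $p=(x,y,t)=(z,t)$ and vector fields
$$X=\partial_x,\qquad Y=\partial_y+x\partial_t,\qquad T=[X,Y]=\partial_t .$$
Throughout the paper, $\nabla=\nabla_{\He}=(X,Y)$ is the \emph{horizontal} gradient, $\Delta=X^2+Y^2$, and
$$J(u,A):=\int_A\big(|\nabla u|^2+\chi_{\{u>0\}}\big).$$
Euclidean derivatives are denoted by $D$, and the classes $C^m$ and $C^{m,\alpha}$ are the Euclidean ones. The rest of the notation is in Section \ref{sec:prel}.

\begin{defin}
Let $A\subset\He$ be open. A nonnegative $u\in HW^{1,2}_{\rm loc}(A)$ is a \emph{minimizer} in $A$ if $J(u,B)\le J(v,B)$ for every metric ball $B\Subset A$ and every $v$ with $u-v\in HW^{1,2}_0(B)$. It is \emph{global} if $A=\He$. We write $\Omega(u):=\{u>0\}$ and $\Gamma(u):=A\cap\partial\Omega(u)$.
\end{defin}

The simplest global minimizers are the \emph{half-plane solutions} $(\nu\cdot z-c)_+$, with $|\nu|=1$. A point of a $C^1$ surface is \emph{characteristic} if $X$ and $Y$ are both tangent there. The main theorem is the following.

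\begin{thm}\label{main}
The free boundary of every minimizer $u$ is an embedded $C^{1,1}$ surface in $\R^3$. More precisely, there are universal $r_0,C>0$ such that, if $u$ is a minimizer in $B_1$ and $0\in\Gamma(u)$, then, up to a rotation and a reflection, $\Omega(u)$ coincides in $B_{r_0}$ with
$$\{x>f(y,t)\}\qquad\text{or}\qquad\{t>g(x,y)\},$$
where the $C^{1,1}$ norm of $f$, respectively $g$, is at most $C$.

In addition, let $\Sigma(u)$ be the set of characteristic points of $\Gamma(u)$. Then:
\begin{itemize}
\item[(i)] $\Gamma(u)\setminus\Sigma(u)$ is of class $C^\infty$, $u|_{\Omega(u)}$ is smooth up to it, and $|\nabla u|=1$ on it;
\item[(ii)] a point of $\Gamma(u)$ lies in $\Sigma(u)$ if and only if no blow-up at that point is a half-plane solution;
\item[(iii)] the Hausdorff dimension of $\Sigma(u)$ for the Carnot--Carath\'eodory distance is at most $2-\delta$, with $\delta>0$ universal.
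\end{itemize}
\end{thm}

For comparison in (iii), the free boundary itself has dimension $3$ for this distance. Theorem \ref{main} goes together with a Bernstein-type result.

\begin{thm}\label{global}
A function $u\not\equiv0$ is a global minimizer if and only if either it is a half-plane solution or, up to a reflection, it has the following properties:
\begin{itemize}
\item[(a)] $u\ge0$ is intrinsically Lipschitz, and $\{u>0\}=\{t>g(z)\}$ for some $g:\R^2\to\R$;
\item[(b)] $\Delta u=0$ and $Tu>0$ in $\{u>0\}$, and $u(z,t)\to\infty$ as $t\to+\infty$;
\item[(c)] $|\nabla u(z,t)|\to1$ as $t\downarrow g(z)$, for almost every $z$.
\end{itemize}
In the second case, $g\in C^{1,1}_{\rm loc}(\R^2)$ and $|D^2g|\le C$, with $C$ universal.
\end{thm}

The second alternative is not empty.

\begin{thm}\label{examples}
There are $\kappa_1,\kappa_2\in\R$ and global minimizers $u_1,u_2$, homogeneous of degree one under the group dilations, such that
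\begin{align*}
\Omega(u_1)&=\{t-xy/2>\kappa_1|z|^2\},&\Sigma(u_1)&=\{0\},\\
\Omega(u_2)&=\{t>\kappa_2x^2\},&\Sigma(u_2)&=\{x=t=0\}.
\end{align*}
\end{thm}

Thus the intrinsic counterpart of the low-dimensional Euclidean theorems, namely that all blow-ups are flat, is already false in $\He$. The regularity that holds at every point is Euclidean, although $u$ itself is in general only $C^{0,1/2}$ in the Euclidean sense. We do not decide whether $C^{1,1}$ can be improved at characteristic points, nor whether $2-\delta$ can be lowered to $1$.

The key step is to prove that global minimizers are monotone in $t$. Savin and Valdinoci \cite{SV} obtained monotonicity in Euclidean problems by cutting off a translation at small cost and then taking maxima and minima. In $\He$, the usual cut-off of a vertical translation produces the integral of $(Tu)^2$, which the energy does not control. We cut it off with contact flows instead (see \cite{KR} for these flows, and \cite{G} for their use with the perimeter). A shift of size $s$ performed at scale $R$ then costs $s^2R^{Q-4}$, where $Q$ is the homogeneous dimension, and $Q=4$ is exactly the critical value. No monotonicity formula is used in $\He$. The $C^{1,1}$ bound follows by compactness, because the Hessian of a graph $t=g(z)$ is invariant under left translations and dilations.

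We also need Euclidean curvature estimates for flat free boundaries. We know of no published reference, so we include a proof of this auxiliary fact. It follows the method of De Silva \cite{DS}, in a higher order form in the spirit of \cite{DFS}. The minimality of monotone solutions comes from a calibration as in \cite{AAC,ABD}; see \cite{EFY} for the Euclidean one-phase problem. Vertically monotone entire solutions of a semilinear equation were found earlier by Birindelli and Lanconelli \cite{BL}.

Section \ref{sec:prel} collects notation and basic estimates, and Section \ref{sec:flat} treats flat free boundaries. Section \ref{sec:mono} is devoted to monotonicity. Theorem \ref{main} is proved in Section \ref{sec:reg}, and Theorems \ref{global} and \ref{examples} in Section \ref{sec:ex}. The letters $c,C$ denote positive universal constants, whose value may vary.

\section{Notation and preliminary results}\label{sec:prel}

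\subsection{The Heisenberg group}
The fields $X,Y,T$ are left-invariant for the product
$$(x,y,t)\cdot(x',y',t')=(x+x',\,y+y',\,t+t'+xy').$$
The dilations are $\delta_r(z,t)=(rz,r^2t)$. We denote by $d$ the Carnot--Carath\'eodory distance and by $B_r(p)$ its balls, with $B_r=B_r(0)$, so that $|B_r|=r^4|B_1|$. If $p^{-1}q=(z,t)$, then $d(p,q)$ is comparable to $|z|+|t|^{1/2}$. The space $HW^{1,2}$ consists of the $L^2$ functions with horizontal gradient in $L^2$, and $HW_0^{1,2}$ is the closure in it of $C_c^\infty$.

By a \emph{rotation} we mean a rotation about the third axis in the coordinates $(x,y,t-xy/2)$. The \emph{reflection} is $(x,y,t)\mapsto(x,-y,-t)$. These maps are polynomial automorphisms that preserve $d$, $J$ and the family of vertical lines. If $u$ is a minimizer, so are
$$u_{p,r}(q):=\frac{u(p\cdot\delta_rq)}r\qquad\text{and}\qquad u^h(z,t):=u(z,t+h).$$
A \emph{blow-up} at $p$ is a limit of $u_{p,r_j}$ with $r_j\to0$.

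The words harmonic, subharmonic and superharmonic refer to $\Delta$. We freely use the Harnack inequality, the weak and strong maximum principles, interior estimates, and the fact that the fundamental solution is comparable to $d^{-2}$, see \cite{BLU}.

\subsection{Basic properties of minimizers}
The next lemma is essentially known, see \cite{AC,FV,FFM}. We recall the arguments since we need universal constants.

\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] A minimizer $u$ is continuous and subharmonic, and it is harmonic in $\Omega(u)$. If $u$ is a minimizer in $B_1$ and $0\in\Gamma(u)$, then $|\nabla u|\le L$ in $B_{1/8}$, with $L$ universal. A global minimizer $u\not\equiv0$ has $\Gamma(u)\ne\varnothing$ and $|\nabla u|\le L$ in $\He$.
\item[(b)] If $u$ is a minimizer in $B_r(p)$ and $p\in\overline{\Omega(u)}$, then $\sup_{B_r(p)}u\ge cr$.
\item[(c)] Let the minimizers $u_j$ have locally equibounded horizontal gradients and converge locally uniformly to $u$. Then $u$ is a minimizer, and interior limits of points of $\Gamma(u_j)$ lie in $\Gamma(u)$. On each compact subset of the interior of $\{u=0\}$, $u_j$ vanishes for large $j$.
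\end{itemize}
\end{lem}

\begin{proof}
(a) Continuity is contained in \cite[Theorem 1.2]{FFM}. Variations supported in $\Omega(u)$ show that $u$ is harmonic there. The competitors $(u-\e\zeta)_+$, with $\zeta\ge0$, show that $\mu:=\Delta u\ge0$. The competitor $u+r\zeta$, with $\zeta$ a cut-off function at scale $r$, gives $\mu(B_r(p))\le Cr^3$ whenever $u$ is a minimizer in $B_{2r}(p)$.

Hence, for $q\in\Gamma(u)\cap B_{1/4}$ and $r\le1/4$, the potential $G$ of $\mu|_{B_{2r}(q)}$ is at most $Cr$. The function $u+G\ge0$ is harmonic in $B_{2r}(q)$, so $u\le Cr$ in $B_r(q)$ by the Harnack inequality. Interior estimates now bound $\nabla u$. A positive global minimizer would be constant. But lowering a positive constant to zero in $B_R$ costs $O(R^2)$ and gains $cR^4$.

(b) We may assume $u(p)>0$. Set $m(r):=r^{-1}\sup_{B_r(p)}u$. Let $\zeta$ be a cut-off function equal to $0$ in $B_{r/2}(p)$ and to $1$ outside $B_{3r/4}(p)$. The competitor $\min\{u,rm(r)\zeta\}$ gives $|\Omega(u)\cap B_{r/2}(p)|\le Cm(r)^2r^4$. By subharmonicity, $m(r/4)\le Cm(r)^3$. If $m(r)$ were small, then $m(4^{-n}r)\to0$, which contradicts $u(p)>0$.

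(c) Let $v-u$ have compact support in a ball $B$. Take a cut-off function $\zeta\in C_c^\infty(B)$ equal to $1$ on this support and outside a subset of $B$ of measure $\sigma$. Then
$$J(u_j,B)\le J(\zeta v+(1-\zeta)u_j,B)\le J(v,B)+C\sigma+o(1),$$
and minimality follows by lower semicontinuity. The other claims follow from (b).
\end{proof}

\begin{lem}\label{visc}
Let $u$ be a minimizer, $q\in\Gamma(u)$, and let $\psi$ be smooth with $\psi(q)=0$.
\begin{itemize}
\item[(a)] If $\psi\le u$ near $q$ and $\Delta\psi(q)>0$, then $|\nabla\psi(q)|\le1$.
\item[(b)] If $u\le\psi_+$ near $q$ and $\Delta\psi(q)<0$, then $|\nabla\psi(q)|\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose $|\nabla\psi(q)|>1$, and put $\phi=\psi-|p-q|^4+\sigma$. For small $\sigma>0$, the function $\zeta=(\phi-u)_+$ is nonzero and compactly supported in a small neighborhood of $q$ where $|\nabla\phi|>1$ and $\Delta\phi>0$. Passing from $u$ to $u+\zeta$ increases the integrand of $J$ by at most $2\nabla\phi\cdot\nabla\zeta$. Indeed, this is convexity where $u>0$, and it is the inequality $|\nabla\phi|^2+1\le2|\nabla\phi|^2$ where $u=0<\zeta$. Hence $0\le-2\int\zeta\Delta\phi<0$, a contradiction.

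(b) Suppose $|\nabla\psi(q)|<1$, and put $\phi=\psi+|p-q|^4-\sigma$ and $\zeta=(u-\phi_+)_+$. Passing from $u$ to $u-\zeta$ increases the integrand by at most $-2\nabla\phi\cdot\nabla\zeta$. Where $\phi\le0<u$, this is because $2\nabla\phi\cdot\nabla u\le|\nabla u|^2+1$. Hence $0\le2\int\zeta\Delta\phi<0$.
\end{proof}

\begin{lem}\label{planar}
A global minimizer $u\not\equiv0$ that does not depend on $t$ is a half-plane solution.
\end{lem}

\begin{proof}
The function $u$ is a global minimizer of the Euclidean functional in $\R^2$. Otherwise, inserting a better planar competitor for $|t|\le N$, and interpolating for $N\le|t|\le N+1$, would gain a multiple of $N$ at a bounded cost. Nonzero global minimizers in $\R^2$ are half-plane solutions, see \cite{AC,W,V}.
\end{proof}

\section{Flatness results}\label{sec:flat}

We say that $u$ is \emph{$\e$-flat} in $B_r(p)$, with $p\in\Gamma(u)$, if for some unit vector $\nu$
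$$(\nu\cdot z-\e)_+\le u_{p,r}\le(\nu\cdot z+\e)_+\qquad\text{in }B_1.$$
By Lemma \ref{basic}(c), minimizers that converge to a half-plane solution are eventually $\e$-flat, for any given $\e>0$. A point $p\in\Gamma(u)$ is \emph{regular} if $u$ is $\e_0$-flat in some ball centered at $p$, where $\e_0$ is the constant below. Otherwise it is \emph{singular}.

\begin{prop}\label{flat}
There is a universal $\e_0>0$ with the following property. Let $u$ be a minimizer in $B_1$, with $0\in\Gamma(u)$, that is $\e$-flat in $B_1$ with $\e\le\e_0$ and $\nu=(1,0)$. Then:
\begin{itemize}
\item[(a)] $u$ is $C\e s^{1/2}$-flat in $B_s$ for all $s\in(0,1]$;
\item[(b)] in a universal neighborhood of $0$, $\Omega(u)=\{x>f(y,t)\}$, with $\|f\|_{C^{2,1/4}}\le C$;
\item[(c)] all points of $\Gamma(u)\cap B_{1/2}$ are regular. This set is a noncharacteristic $C^\infty$ surface, $u|_{\Omega(u)}$ is smooth up to it, and $|\nabla u|=1$ on it.
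\end{itemize}
\end{prop}

In particular, (a) shows that
\begin{equation}\label{liouv}
\begin{gathered}
\text{a global minimizer that is $\e_0$-flat in $B_{R_j}(q)$, with $R_j\to\infty$,}\\
\text{is a half-plane solution.}
\end{gathered}
\end{equation}

\subsection{The linearized problem}
We will use the barrier
\begin{equation}\label{barrier}
b:=x+2x^2-y^2-t^2\qquad\text{in}\qquad\mathcal D:=\{0\le x\le1/10,\ y^2+t^2\le1/4\}.
\end{equation}
In $\mathcal D$ we have $\Delta b=2-2x^2>0$, $Xb>0$ and $b<1/2$. Moreover, $b<-1/10$ where $y^2+t^2=1/4$.

\begin{lem}\label{linear}
Let $w_*\le w^*$ be functions from $B_1\cap\{x\ge0\}$ to $[-1,1]$, lower and upper semicontinuous respectively, that are equal and harmonic where $x>0$. Assume that no smooth $P$ touches $w_*$ or $-w^*$ from below at a point of $\{x=0\}$ where $\Delta P>0$ and $XP>0$.

Then $w:=w_*=w^*$ is continuous. In $B_{r_1}\cap\{x\ge0\}$, with $r_1$ universal, $w$ is smooth, $\|w\|_{C^m}\le C_m$ for all $m$, and $Xw=0$ on $\{x=0\}$.
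\end{lem}

\begin{proof}
The hypotheses are invariant under dilations and Euclidean translations in $(y,t)$, so we may replace $B_1$ by a large ball. They imply a comparison principle: if $\Delta P>0$, and $XP>0$ on $\{x=0\}$, then neither $w_*-P$ nor $-w^*-P$ has a local minimum relative to $\{x\ge0\}$.

\step{Step 1: continuity.} Normalize so that $\inf w_*=0$ and $\sup w^*=1$. Replacing the pair by $(1-w^*,1-w_*)$ if needed, assume $w_*(1/10,0,0)\ge1/2$. By the Harnack inequality, $w_*\ge c$ on $\mathcal D\cap\{x=1/10\}$. By comparison, $w_*\ge c(b+1/10)$ in $\mathcal D$. Hence $\sup w^*-\inf w_*$ drops by a fixed factor in a smaller half-ball. Iterating at each point of $\{x=0\}$, we find that $w_*=w^*$ is continuous.

\step{Step 2: regularity of weak solutions.} The argument is of the type used in \cite{KN}. Let $E:=\{x>0,\ x^2+y^2+t^2<1\}$. Let $\mathcal H$ be the closure of $C^\infty(\overline E)$ in $HW^{1,2}(E)$, and $\mathcal H_0$ the closure of those functions that vanish near the spherical part $S$ of $\partial E$. We call $h\in\mathcal H$ a weak solution if $\int_E\nabla h\cdot\nabla\zeta=0$ for all $\zeta\in\mathcal H_0$.

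For $F\in H^1(0,\infty)$ and $\eta,\tau\in\R$ we have
$$|\tau|\int_0^\infty|F|^2\,dx\le C\int_0^\infty\big(|F'|^2+(\eta+x\tau)^2|F|^2\big)\,dx .$$
Indeed, by scaling we may take $|\tau|=1$, and then the potential is at least $1$ outside an interval of length $2$. Also, $|\eta|\le|\tau|+1+(\eta+x\tau)^2$ for $0\le x\le1$. Taking the Fourier transform in $(y,t)$, we obtain, for $\zeta\in\mathcal H_0$ and $e=(0,e_2,e_3)$,
$$\|\zeta(\cdot+e)-\zeta\|_{L^2}\le C|e|^{1/2}\|\zeta\|_{HW^{1,2}}.$$
Together with the Caccioppoli inequality, this bounds $h(\cdot+e)-h$ by $C|e|^{1/2}\|h\|_{L^2(E)}$ in $L^2$ of a smaller half-ball.

Such differences are again weak solutions. Hence the $m$-th differences of $h$ are $O(|e|^{m/2})$ for every $m$, and all derivatives of $h$ in $(y,t)$ are in $L^2$ away from $S$. They are weak solutions too, so their $x$-derivatives are in $L^2$ away from $S$. The equation $\partial_x^2h=-Y^2h$ controls the remaining derivatives. Therefore $h$ is smooth in $\overline E\setminus S$, with local $C^m$ bounds in terms of $\|h\|_{L^2(E)}$, and $Xh=0$ on $\{x=0\}$.

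\step{Step 3: comparison.} Given $\sigma>0$, take a polynomial $\phi$, even in $x$, with $|\phi-w|\le\sigma$ on $S$. By the Lax--Milgram theorem and the Poincar\'e inequality in the variable $x$, there is a weak solution $h\in\phi+\mathcal H_0$. The function $\omega=1-x^2-y^2-t^2\in\mathcal H_0$ satisfies $\Delta\omega\le-4$, and $X\omega=X\phi=0$ on $\{x=0\}$. So $|h-\phi|\le C_\phi\,\omega$ by the weak maximum principle. Thus $h$ is continuous in $\overline E$ and equals $\phi$ on $S$.

Comparing $\pm w$ with $\pm h+\sigma'(x+x^2)$ and letting $\sigma'\downarrow0$, we get $|w-h|\le\sigma$ in $E$. The claim follows from Step 2 as $\sigma\to0$.
\end{proof}

\subsection{Approximation by analytic solutions}
Fix an integer $k\ge1$. In the rest of this section, constants may depend on $k$. Give weight $1$ to $x,y$ and weight $2$ to $t$. Let $\mathcal P$ be the space of polynomials $\varphi(y,t)$ of weighted degree at most $k$ with $\varphi(0)=0$. Let $|\varphi|$ be the sum of the absolute values of the coefficients, and set $\varphi_r(y,t):=\varphi(ry,r^2t)/r$. Then
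\begin{equation}\label{scal}
r^{k-1}|\varphi|\le|\varphi_r|\le|\varphi|\qquad\text{for }0<r\le1 .
\end{equation}
For small $\varphi\in\mathcal P$, let $U_\varphi$ solve the noncharacteristic Cauchy problem
$$\Delta U_\varphi=0,\qquad U_\varphi=0\ \text{ and }\ XU_\varphi=\big(1+(\partial_y\varphi+\varphi\,\partial_t\varphi)^2\big)^{-1/2}\ \text{ on }\{x=\varphi\}.$$
The last condition says that $|\nabla U_\varphi|=1$ on $\{x=\varphi\}$. By the Cauchy--Kovalevskaya theorem, with the coefficients of $\varphi$ as parameters, $U_\varphi(p)$ is analytic in $(\varphi,p)$ near $(0,0)$. By uniqueness, $U_{\varphi_r}=(U_\varphi)_{0,r}$. Hence $U_\varphi$ is defined in $B_2$ for small $\varphi$, and $\|U_\varphi-x\|_{C^m(B_1)}\le C_m|\varphi|$.

The derivative of $\varphi\mapsto U_\varphi$ at $0$ in the direction $\psi$ is the analytic harmonic function with Cauchy data $(-\psi,0)$ on $\{x=0\}$. So, if $P$ is a harmonic polynomial with $XP=0$ and $P=\psi\in\mathcal P$ on $\{x=0\}$, then
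\begin{equation}\label{diff}
U_{\varphi-\e\psi}=U_\varphi+\e P+O(\e|\varphi|+\e^2)\qquad\text{in }B_1 .
\end{equation}
We call $u$ \emph{$(\varphi,\e)$-trapped} in $B_r$ if $(U_\varphi-\e)_+\le u\le(U_\varphi+\e)_+$ there.

\begin{lem}\label{improve}
There are $\theta\in(0,1/2)$ and $\delta_0,C>0$ such that the following holds. Let $u$ be a minimizer in $B_1$, with $0\in\Gamma(u)$, that is $(\varphi,\e)$-trapped in $B_1$, where $|\varphi|\le\delta_0$ and $0<\e\le\delta_0$. Then $u$ is $(\varphi',\e\theta^{k+1/2})$-trapped in $B_\theta$, for some $\varphi'\in\mathcal P$ with $|\varphi'-\varphi|\le C\e$.
\end{lem}

\begin{proof}
The constants $\theta$ and $C$ are fixed in Step 3. Suppose that the claim fails for $u_j,\varphi_j,\e_j$, with $|\varphi_j|+\e_j\to0$.

\step{Step 1: compactness.} Put $U_j=U_{\varphi_j}$, $K_j=\overline{\Omega(u_j)}\cap B_1$ and $w_j=(u_j-U_j)/\e_j$ on $K_j$. Then $|w_j|\le1$, and $w_j$ is harmonic in $\Omega(u_j)$. For some $\sigma_j\to0$,
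\begin{equation}\label{strip}
B_1\cap\{x>\sigma_j\}\subset\Omega(u_j)\subset\{x\ge-\sigma_j\}.
\end{equation}
Along a subsequence, $w_j$ converges locally uniformly in $B_1\cap\{x>0\}$. Let $w_*(q)$ and $w^*(q)$ be the smallest and the largest limit point of $w_j(q_j)$, over all sequences $K_j\ni q_j\to q$.

\step{Step 2: the boundary condition.} Suppose that $P$ touches $w_*$ from below at $q\in\{x=0\}$, with $\Delta P(q)>0$ and $XP(q)>0$. We may assume that the touching is strict. Along a subsequence, there are $K_j\ni q_j\to q$ and $c_j\to0$ such that
$$u_j\ge\Psi_j:=U_j+\e_j(P+c_j)$$
on $K_j$ in a fixed neighborhood of $q$, with equality at $q_j$. Since $\Delta\Psi_j>0$, we have $q_j\in\Gamma(u_j)$ and $\Psi_j(q_j)=0$. By \eqref{strip}, from a point near $q$ outside $K_j$ we reach $\Gamma(u_j)$ by increasing $x$. As $X\Psi_j>0$, it follows that $\Psi_j\le u_j$ in a full neighborhood of $q_j$.

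The point $q_j$ is at distance $O(\e_j)$ from $\{U_j=0\}$, and $X|\nabla U_j|^2=O(|\varphi_j|)$. Hence $|\nabla U_j(q_j)|^2=1+o(\e_j)$, and
$$|\nabla\Psi_j(q_j)|^2=1+2\e_jXP(q)+o(\e_j)>1,$$
which contradicts Lemma \ref{visc}(a).

If instead $P$ touches $w^*$ from above, with $\Delta P(q)<0$ and $XP(q)<0$, we get $u_j\le(\Psi_j)_+$ near $q_j\in\Gamma(u_j)$. The same computation then contradicts Lemma \ref{visc}(b).

\step{Step 3: conclusion.} Lemma \ref{linear} applies. Since $w_*=w^*$, the functions $w_j$ converge locally uniformly to $w$, and $w(0)=0$. Let $P$ be the Taylor polynomial of $w$ at $0$ of weighted degree $k$. By the homogeneity of $\Delta$ and $X$, it is harmonic and $XP=0$ on $\{x=0\}$. Moreover, $\psi:=P|_{x=0}\in\mathcal P$ satisfies $|\psi|\le C$, and $|w-P|\le C\theta^{k+1}$ in $B_{3\theta}\cap\{x\ge0\}$.

Set $\varphi_j'=\varphi_j-\e_j\psi$. By \eqref{diff}, for $\theta$ small and $j$ large,
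$$|u_j-U_{\varphi_j'}|\le\e_j\big(C\theta^{k+1}+o(1)\big)\le\e_j\theta^{k+1/2}\qquad\text{on }K_j\cap B_{3\theta}.$$
Increasing $x$ as in Step 2, we also find $U_{\varphi'_j}\le\e_j\theta^{k+1/2}$ in $B_\theta\setminus K_j$. So $u_j$ is trapped as claimed, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We proceed in three steps.

\step{Step 1: iteration.} Let $\e$ be small, depending on $k$, and put $a_n=\e\theta^{n(k-1/2)}$. Starting from $\varphi^0=0$, Lemma \ref{improve} gives $\varphi^{n+1}=(\varphi^n+\psi^n)_\theta$, with $|\psi^n|\le Ca_n$, such that $u_{0,\theta^n}$ is $(\varphi^n,a_n)$-trapped in $B_1$. The lemma can be applied at each stage, since $|\varphi^n|\le C\e$ by \eqref{scal}.

Again by \eqref{scal}, the series $\varphi:=\sum_n(\psi^n)_{\theta^{-n}}$ converges, $|\varphi|\le C\e$, and $|\varphi_{\theta^n}-\varphi^n|\le Ca_n$. Therefore $u$ is $(\varphi,C\e s^{k+1/2})$-trapped in $B_s$ for all $s\le1$. Now $\varphi_s=\lambda y+O(\e s)$ for some $\lambda$, and $U_{\lambda y}=(x-\lambda y)/\sqrt{1+\lambda^2}$. This proves (a).

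If $q\in\Gamma(u)\cap B_{1/2}$, then $u$ is $4\e$-flat in $B_{1/2}(q)$, in the same direction. So the above applies at $q$. In particular $q$ is regular. Moreover, there is a harmonic function $U^q$, at distance $C_m\e$ from $x-x(q)$ in each $C^m$, with $U^q(q)=0$, $|\nabla U^q(q)|=1$ and
\begin{equation}\label{point}
|u(p)-U^q(p)|\le C\e\,d(p,q)^{k+1/2}\qquad\text{for }p\in\overline{\Omega(u)}\cap B_{1/2}(q).
\end{equation}

\step{Step 2: the graph.} By flatness, each line parallel to the $x$-axis and close to $0$ meets $\Gamma(u)$. Since $XU^q\ge1/2$, \eqref{point} shows that it does so only once. Hence $\Omega(u)=\{x>f(y,t)\}$ near $0$.

Write $q=(f(\xi_0),\xi_0)$ and $p=(f(\xi),\xi)$. Near $q$, the zero set of $U^q$ is the graph of a function $f^q$ with bounded $C^m$ norms, and \eqref{point} gives $|f(\xi)-f^q(\xi)|\le C\e\,d(p,q)^{k+1/2}$. Also
$$d(p,q)\le C|f(\xi)-f^q(\xi)|+C|\xi-\xi_0|^{1/2}.$$
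Absorbing the first term, we obtain $|f(\xi)-f^q(\xi)|\le C|\xi-\xi_0|^{k/2+1/4}$.

We now use Campanato's theorem \cite{C}: a function that is uniformly approximated at every point to order $m+\alpha$, $0<\alpha<1$, by polynomials of degree $m$ is of class $C^{m,\alpha}$. The choice $k=4$ fixes $\e_0$ and gives (b).

\step{Step 3: smoothness.} By (a), at a regular point and at a small enough scale, Steps 1 and 2 apply with any $k$. So $\Gamma(u)$ is smooth there, and it is noncharacteristic by (b).

Let $p\in\Omega(u)$ be close to such a point, let $q$ be a nearest point of $\Gamma(u)$, and put $s=d(p,q)$. The function $u-U^q$ is harmonic and $O(s^{k+1/2})$ in $B_s(p)$. Hence its Euclidean derivatives at $p$ of order at most $k/2$ are $O(s^{1/2})$. As $k$ is arbitrary, $u$ is smooth up to $\Gamma(u)$, with $|\nabla u|=1$ on it.
\end{proof}

\section{Monotonicity of global minimizers}\label{sec:mono}

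The next lemma is where the value $Q=4$ enters.

\begin{lem}\label{shift}
Let $u$ be a global minimizer, $h\in\R$, and $R,\sigma>0$. There are $R'>R$ and a nonnegative $\widetilde u\in HW^{1,2}_{\rm loc}(\He)$ such that $\widetilde u=u^h$ in $B_R$, $u-\widetilde u$ has compact support in $B_{R'}$, and
$$J(\widetilde u,B_{R'})\le J(u,B_{R'})+\sigma .$$
\end{lem}

\begin{proof}
We first perform one small shift, and then combine many of them.

\step{Step 1: a contact deformation.} Fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$, and let $\Phi_s$ be the flow of
$$W:=\zeta T+(Y\zeta)X-(X\zeta)Y .$$
The $T$-components of $[W,X]$ and $[W,Y]$ vanish. So $\Phi_s$ preserves the distribution spanned by $X$ and $Y$. For $|s|\le s_0$ small, $\Phi_s(z,t)=(z,t+s)$ near $\overline{B_1}$, and $\Phi_s$ is the identity outside a compact subset of $B_2$. A change of variables gives
$$J(v\circ\Phi_s,B_2)=\int_{B_2}\big(A_s\nabla v\cdot\nabla v+a_s\chi_{\{v>0\}}\big),$$
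where the $2\times2$ matrix $A_s$ and the function $a_s$ are smooth in $(s,p)$ and do not depend on $v$. The derivative $Tv$ does not appear.

If $v$ is a global minimizer, this function of $s$ has a minimum at $s=0$. Its second derivative is universally bounded, because $|\nabla v|\le L$. Hence $J(v\circ\Phi_s,B_2)\le J(v,B_2)+Cs^2$.

For $|s|\le s_0\varrho^2$, set $\Phi^\varrho_s:=\delta_\varrho\circ\Phi_{s/\varrho^2}\circ\delta_{1/\varrho}$. Then $v\circ\Phi_s^\varrho$ equals $v^s$ near $\overline{B_\varrho}$ and equals $v$ near $\partial B_{2\varrho}$. By scaling,
\begin{equation}\label{cost}
J(v\circ\Phi^\varrho_s,B_{2\varrho})\le J(v,B_{2\varrho})+C\varrho^4\Big(\frac s{\varrho^2}\Big)^2=J(v,B_{2\varrho})+Cs^2 .
\end{equation}

\step{Step 2: summation over dyadic annuli.} Enlarge $R$ so that $|h|\le s_0R^2$. Take $N\ge1$, $s=h/N$ and $R_i=2^iR$. The functions $v_i:=u^{(N-i)s}$, $0\le i\le N$, are global minimizers. Define $\widetilde u:=v_0=u^h$ in $B_{R_0}$,
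$$\widetilde u:=v_i\circ\Phi_s^{R_{i-1}}\quad\text{in }B_{R_i}\setminus B_{R_{i-1}},\qquad1\le i\le N,$$
and $\widetilde u:=v_N=u$ outside $B_{R_N}$. The pieces agree near the interfaces, since $v_i^s=v_{i-1}$. For the same reason, \eqref{cost} reads
$$J(v_{i-1},B_{R_{i-1}})+J(\widetilde u,B_{R_i}\setminus B_{R_{i-1}})\le J(v_i,B_{R_i})+Cs^2 .$$
Summing over $i$, we get $J(\widetilde u,B_{R_N})\le J(u,B_{R_N})+Ch^2/N$. It remains to take $N$ large.
\end{proof}

\begin{lem}\label{max}
If $u$ is a global minimizer, so is $\max\{u,u^h\}$ for every $h\in\R$.
\end{lem}

\begin{proof}
Take $\widetilde u$ from Lemma \ref{shift}, and put $M=\max\{u,\widetilde u\}$ and $m=\min\{u,\widetilde u\}$. In $B_{R'}$ we have $J(M)+J(m)=J(u)+J(\widetilde u)$ and $J(m)\ge J(u)$. Hence $J(M)\le J(u)+\sigma$.

Let $v$ be a competitor for $\max\{u,u^h\}$ in $B_R$. Extended by $M$, it is a competitor for $u$ in $B_{R'}$. So
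$$J(u,B_{R'})\le J(M,B_{R'})-J(M,B_R)+J(v,B_R).$$
Since $M=\max\{u,u^h\}$ in $B_R$, this gives $J(\max\{u,u^h\},B_R)\le J(v,B_R)+\sigma$, and $\sigma$ is arbitrary.
\end{proof}

\begin{prop}\label{mono}
Let $u\not\equiv0$ be a global minimizer that is not a half-plane solution. Then, up to the reflection:
\begin{itemize}
\item[(a)] $Tu>0$ in $\Omega(u)$, $u$ is nondecreasing in $t$, and $u(z,t)\to\infty$ as $t\to+\infty$;
\item[(b)] $Tu>0$ at the regular points of $\Gamma(u)$, so that $T$ is not tangent there;
\item[(c)] each vertical line meets $\Gamma(u)$ at most once.
\end{itemize}
\end{prop}

\begin{proof}
In Steps 1 and 2, $u$ is any nonzero global minimizer.

\step{Step 1: monotonicity in each component.} Let $O$ be a connected component of $\Omega(u)$. By Lemma \ref{max}, the function $\max\{u,u^h\}-u\ge0$ is harmonic in $O$. By the strong maximum principle, for every $h$,
\begin{equation}\label{dich}
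\text{either }u^h>u\text{ in }O,\qquad\text{or }u^h\le u\text{ in }O .
\end{equation}
Letting $h\downarrow0$ along a sequence, we see that the harmonic function $Tu$ does not change sign in $O$. So it is positive, negative or identically zero in $O$. If $Tu\ge0$ in $O$, then $O$ contains the upward vertical ray from each of its points. If $Tu\le0$, it contains the downward ray.

Consequently, on each vertical line $u$ is first nonincreasing and then nondecreasing, where either part may be missing. The limits $u^{\pm\infty}(z):=\lim_{t\to\pm\infty}u(z,t)$ exist, and $u\le\max\{u^{+\infty},u^{-\infty}\}$. By the Lipschitz bound, each limit is either finite everywhere or infinite everywhere, and the convergence is locally uniform in $z$.

\step{Step 2: if both limits are finite, then $u$ is a half-plane solution.} Letting $h\to+\infty$ in Lemma \ref{max}, we find that $\max\{u,u^{+\infty}\}$ is a global minimizer. Translating it vertically and letting the translation tend to $-\infty$, so is $\max\{u^{-\infty},u^{+\infty}\}$. By Lemma \ref{planar}, this function is a half-plane solution. After a rotation and a translation, $u\le x_+$.

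Take $q\in\Gamma(u)$ and a limit $v$ of $u_{q,R_j}$, with $R_j\to\infty$. Then $v$ is a global minimizer, $0\in\Gamma(v)$ and $v\le x_+$. The function $x-v\ge0$ is superharmonic in $\{x>0\}$. Suppose that it does not vanish identically there. Then it is positive, and the maximum principle gives $x-v\ge cb$ in $\mathcal D$ for some small $c>0$, with $b$ as in \eqref{barrier}. So $v\le(x-cb)_+$ near $0$. But $\Delta(x-cb)<0$ and $|\nabla(x-cb)(0)|=1-c$, which contradicts Lemma \ref{visc}(b).

Hence $v=x_+$, and $u$ is a half-plane solution by \eqref{liouv}.

\step{Step 3: proof of (a).} By Step 2, up to the reflection, $u^{+\infty}\equiv\infty$. As this limit is locally uniform, a single component $O$ contains an upward ray of every vertical line. In particular, $Tu>0$ in $O$.

Suppose that there is another component $O'$. It contains no upward ray, so it contains the downward ray from each of its points. Fix $p\in O'$, and take $h>0$ so large that $u^h(p)>u(p)$ and $p+(0,0,h)\in O$. By \eqref{dich}, $u^h>0$ in $O'$. So the connected set $O'+(0,0,h)$ lies in $\Omega(u)$, and therefore in $O$. But this set contains $p$, a contradiction. Hence $\Omega(u)=O$, and (a) follows.

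\step{Step 4: proof of (b).} Let $q$ be a regular point. The function $w=Tu$ is positive and harmonic in $\Omega(u)$, and it is smooth up to the boundary near $q$. Suppose $w(q)=0$. Then $T$ is tangent to $\Gamma(u)$ at $q$. Differentiating $|\nabla u|^2=1$ along $T$, which commutes with $X$ and $Y$, we get $\nabla u\cdot\nabla w=0$ at $q$.

This contradicts the Hopf lemma, whose proof applies here. Indeed, put $\psi=u-|p-q|^2$. Since $|\nabla\psi(q)|=1$, the function $e^{\lambda\psi}-1$ is subharmonic in $\Omega(u)$ near $q$ for large $\lambda$. The closure of $\{\psi>0\}$ meets $\Gamma(u)$ only at $q$. So $w\ge c(e^{\lambda\psi}-1)$ in $\{\psi>0\}$ near $q$, for some $c>0$, and thus $\nabla u\cdot\nabla w>0$ at $q$.

\step{Step 5: proof of (c).} Suppose that two points of $\Gamma(u)$ lie on one vertical line. By (a), $u$ vanishes on the segment between them, and $\overline{\Omega(u)}$ is invariant under upward translations. So the whole segment lies in $\Gamma(u)$.

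A blow-up at its midpoint is a nonzero global minimizer that vanishes on the $t$-axis. By Steps 1 and 2, it is a half-plane solution. Hence the midpoint is regular. But $T$ is tangent to $\Gamma(u)$ there, which contradicts (b).
\end{proof}

\section{$C^{1,1}$ regularity of the free boundary and proof of Theorem \ref{main}}\label{sec:reg}

We now transfer Proposition \ref{mono} to local minimizers. Fix $h_0\in(0,1)$ such that $\{|z|\le h_0,\ |t|\le h_0\}\subset B_{1/2}$.

\begin{lem}\label{cone}
There are universal $r_*\in(0,1/4)$, $c_*\in(0,h_0)$ and $C$ with the following property. Let $u$ be a minimizer in $B_1$, with $0\in\Gamma(u)$, that is not $\e_0$-flat in $B_{r_*}$. For $p\in\Gamma(u)\cap B_{r_*}$, let $\rho(p)$ be the largest $r\in(0,r_*]$ such that $u$ is $\e_0$-flat in $B_r(p)$, with $\rho(p):=0$ if $p$ is singular. Then:
\begin{itemize}
\item[(a)] if $p,q\in\Gamma(u)\cap B_{r_*}$ and $p^{-1}q=(z,t)$, then
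$$|t|\le C|z|\big(|z|+\rho(p)\big);$$
\item[(b)] up to the reflection, $u(z,h_0r_*^2)>0$ and $u(z,-h_0r_*^2)=0$ for $|z|\le c_*r_*$.
\end{itemize}
\end{lem}

\begin{proof}
Otherwise, for every large $j$ there is a minimizer $u_j$ for which (a) or (b) fails with $r_*=c_*=1/j$ and $C=j$. We pass to subsequences without mention.

\step{Step 1: the case in which (b) fails.} The functions $(u_j)_{0,1/j}$ converge to a global minimizer $v$, with $0\in\Gamma(v)$. They are not $\e_0$-flat in $B_1$, so $v$ is not a half-plane solution. By Proposition \ref{mono}(a) and (c), up to the reflection, $(0,0,h_0)\in\Omega(v)$ and $(0,0,-h_0)\notin\overline{\Omega(v)}$. By Lemma \ref{basic}(c), (b) then holds for large $j$, a contradiction.

\step{Step 2: the case in which (a) fails.} Let $p_j,q_j$ violate (a), and put
$$r_j:=\max\{\rho(p_j),d(p_j,q_j)\}\in(0,2/j].$$
The functions $v_j:=(u_j)_{p_j,r_j}$ converge to a global minimizer $v$, with $0\in\Gamma(v)$.

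We claim that $v$ is not a half-plane solution. Indeed, if $2r_j\le1/j$, then $u_j$ is not $\e_0$-flat in $B_{2r_j}(p_j)$. Otherwise $r_j$ is comparable to $1/j$, and $u_j$ is not $\e_0$-flat in $B_{1/j}$. In both cases, $v_j$ fails to be $\e_0$-flat in a ball with bounded center and with radius comparable to $1$. This proves the claim, so Proposition \ref{mono} applies to $v$.

The points $(z_j,t_j):=\delta_{1/r_j}(p_j^{-1}q_j)$ lie in $\Gamma(v_j)\cap\overline{B_1}$ and satisfy
\begin{equation}\label{viol}
|t_j|>j|z_j|\big(|z_j|+\rho(p_j)/r_j\big).
\end{equation}
Hence $z_j\to0$, and the limit of $(z_j,t_j)$ is a point of $\Gamma(v)$ on the $t$-axis. By Proposition \ref{mono}(c), $t_j\to0$.

It follows that $d(p_j,q_j)<r_j$, and so $r_j=\rho(p_j)$, for large $j$. Thus $v_j$ and $v$ are $\e_0$-flat in $B_1$. By Proposition \ref{flat}(b), the surfaces $\Gamma(v_j)$ converge to $\Gamma(v)$ in $C^1$ near $0$. They contain the points $0$ and $(z_j,t_j)\to0$, and \eqref{viol} now reads $|t_j|>j|z_j|$. Therefore $T$ is tangent to $\Gamma(v)$ at the regular point $0$, which contradicts Proposition \ref{mono}(b).
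\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Left translations and dilations are affine maps of $\R^3$, so it suffices to consider a minimizer in $B_1$ with $0\in\Gamma(u)$. If $u$ is $\e_0$-flat in $B_{r_*}$, Proposition \ref{flat}(b) gives the representation $\{x>f(y,t)\}$. In Steps 1 to 3 we assume that it is not, so that Lemma \ref{cone} applies.

\step{Step 1: the vertical graph.} Let $\mathcal U:=\{|z|<c_*r_*\}\subset\R^2$. By Lemma \ref{cone}(b), for each $z\in\mathcal U$ the segment $\{z\}\times[-h_0r_*^2,h_0r_*^2]$ meets $\Gamma(u)$. By Lemma \ref{cone}(a), it does so at exactly one point $p(z)=(z,g(z))$. Hence $\Omega(u)=\{t>g(z)\}$ in the union of these segments.

Write $\rho(z):=\rho(p(z))$. By the group law, Lemma \ref{cone}(a) becomes
\begin{equation}\label{taylor}
|g(z')-g(z)-x(y'-y)|\le C|z'-z|\big(|z'-z|+\rho(z)\big)\qquad\text{for }z,z'\in\mathcal U .
\end{equation}
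In particular, $g$ is Lipschitz.

\step{Step 2: first derivatives.} Let $Z:=\{z\in\mathcal U:\rho(z)=0\}$ be the projection of the singular points. By Proposition \ref{flat}(c), $Z$ is relatively closed. Over $\mathcal U\setminus Z$, the free boundary is a smooth surface and a Lipschitz graph, so $g$ is smooth there. At the points of $Z$, $g$ is differentiable by \eqref{taylor}. Thus
$$V(z):=Dg(z)-(0,x)$$
is defined everywhere in $\mathcal U$, and \eqref{taylor} gives
\begin{equation}\label{Vrho}
|V(z)|\le C\rho(z).
\end{equation}
If $z_0\in Z$, then Proposition \ref{flat}(c) yields $\rho(z)\le2d(p(z),p(z_0))$, which tends to $0$ as $z\to z_0$. So $V$ is continuous in $\mathcal U$ and vanishes on $Z$.

\step{Step 3: second derivatives.} Let $z\notin Z$ and $\rho=\rho(z)$. Near $0$, the free boundary of $u_{p(z),\rho}$ is the graph of
$$\widetilde g(\zeta):=\rho^{-2}\big(g(z+\rho\zeta)-g(z)-\rho x\zeta_2\big),$$
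and
$$D\widetilde g(0)=V(z)/\rho,\qquad D^2\widetilde g(0)=D^2g(z).$$
The function $u_{p(z),\rho}$ is $\e_0$-flat in $B_1$. By Proposition \ref{flat}(b), the Euclidean second fundamental form of its free boundary at $0$ is universally bounded. By \eqref{Vrho}, so is the slope $D\widetilde g(0)$. We conclude that
\begin{equation}\label{hess}
|D^2g|\le C\qquad\text{in }\mathcal U\setminus Z .
\end{equation}
So $V$ is continuous, vanishes on the closed set $Z$, and satisfies $|DV|\le C$ elsewhere. Integrating along segments, we find that $V$ is Lipschitz in $\mathcal U$ with a universal constant. Therefore $\|g\|_{C^{1,1}(\mathcal U)}\le C$, which proves the first part of the theorem.

\step{Step 4: characteristic points.} Regular points are noncharacteristic, by Proposition \ref{flat}(c). If $p$ is singular, Steps 1 to 3 apply to $u_{p,r}$ for small $r$. They give $V(0)=0$, which means that $X$ and $Y$ are tangent at $p$. Hence $\Sigma(u)$ is exactly the set of singular points, and (i) follows from Proposition \ref{flat}(c). By Lemma \ref{basic}(c) and Proposition \ref{flat}(a), a point is regular if and only if some blow-up at it is a half-plane solution. This is (ii).

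\step{Step 5: dimension of the characteristic set.} We work near a singular point, with the notation above. For every disc $\mathcal U'\Subset\mathcal U$ of radius $r$,
$$\oint_{\partial\mathcal U'}V\cdot d\ell=\oint_{\partial\mathcal U'}(dg-x\,dy)=-\pi r^2 .$$
So $|V|\ge r/2$ at some point of $\partial\mathcal U'$. Since $V$ is Lipschitz, a disc of radius $cr$ around that point misses $Z$. Thus $Z$ is porous with a universal constant, and its Euclidean Hausdorff dimension is at most $2-\delta$. Finally, Lemma \ref{cone}(a) gives $d(p(z),p(z'))\le C|z-z'|$ for $z,z'\in Z$. This proves (iii).
\end{proof}

\section{Global solutions and proofs of Theorems \ref{global} and \ref{examples}}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{global}]
We prove the two implications separately.

\step{Step 1: necessity.} Let $u\not\equiv0$ be a global minimizer that is not a half-plane solution. Proposition \ref{mono} gives (b), up to the reflection. The Hessian of a vertical graph is invariant under left translations and dilations, so we may assume $0\in\Gamma(u)$. By \eqref{liouv}, for all large $R$ the function $u_{0,R}$ is not $\e_0$-flat in $B_{r_*}$.

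By the proof of Theorem \ref{main}, $\Gamma(u)$ contains a $C^{1,1}$ graph over $\{|z|<c_*r_*R\}$ whose Hessian is universally bounded. Letting $R\to\infty$ and using Proposition \ref{mono}(a) and (c), we get $\Omega(u)=\{t>g(z)\}$, with $g$ defined on $\R^2$ and $|D^2g|\le C$. Together with Lemma \ref{basic}(a), this gives (a). Property (c) follows from Theorem \ref{main}(i) and (iii).

\step{Step 2: sufficiency.} Let $u$ satisfy (a)--(c). For $z\in\R^2$ and $\lambda>0$, let $\xi(z,\lambda)\in\R^2$ be the value of $\nabla u$ at the unique point above $z$ where $u=\lambda$. The field $\xi$ is smooth and bounded, and $|\xi(z,\lambda)|\to1$ as $\lambda\to0$ for almost every $z$. Since $\nabla u=\xi(z,u)$ in $\Omega(u)$, the equation $\Delta u=0$ becomes
$$2\operatorname{div}_z\xi+\partial_\lambda|\xi|^2=0 .$$

Let $v$ be a competitor for $u$ in a ball $B$. By truncation, we may assume that $v$ is nonnegative and bounded. For $\sigma>0$, put $F(z,\lambda):=2\int_\sigma^{\max\{\lambda,\sigma\}}\xi(z,\lambda')\,d\lambda'$. Then
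$$X\big[F_1(z,v)\big]+Y\big[F_2(z,v)\big]=\chi_{\{v>\sigma\}}\big(2\xi(z,v)\cdot\nabla v-|\xi(z,v)|^2+|\xi(z,\sigma)|^2\big).$$
The integral of the left-hand side over $B$ is the same for $v$ and for $u$. Letting $\sigma\to0$, we obtain
$$J(u,B)=\int_{B\cap\{v>0\}}\big(2\xi(z,v)\cdot\nabla v-|\xi(z,v)|^2+1\big)\le J(v,B).$$
For a half-plane solution, the same computation works with $\xi\equiv\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
We treat the two examples together, by setting
$$(a,s,\tau)=\big(1,\ |z|^2/4,\ t-xy/2\big)\qquad\text{or}\qquad(a,s,\tau)=\big(1/2,\ x^2/2,\ t\big).$$
In both cases, for $u=U(s,\tau)$,
$$\Delta u=\frac sa\Big(U_{ss}+U_{\tau\tau}+\frac asU_s\Big),\qquad|\nabla u|^2=\frac sa\big(U_s^2+U_\tau^2\big),\qquad Tu=U_\tau .$$
Write $s=R\sin\vartheta$ and $\tau=R\cos\vartheta$, with $0\le\vartheta\le\pi$. Up to a factor, the only solution of $\Delta u=0$ that is homogeneous of degree $\lambda$ in $(s,\tau)$ and smooth at $\vartheta=0$ is
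$$U_\lambda=R^\lambda f_\lambda(\vartheta),\qquad f_\lambda(\vartheta):={}_2F_1\Big(-\lambda,\ \lambda+a;\ \frac{a+1}2;\ \sin^2\frac\vartheta2\Big),\qquad0\le\vartheta<\pi .$$

In the series for $f_{1/2}$, all coefficients after the first are negative. So $f_{1/2}'<0$ in $(0,\pi)$. As $\vartheta\to\pi$, Gauss' theorem shows that $f_{1/2}$ tends to $-\infty$ if $a=1$, and to $-1$ if $a=1/2$. Hence $f_{1/2}$ has a unique zero $\vartheta_0\in(0,\pi)$. By uniqueness, $\partial_\tau U_{1/2}=\frac12U_{-1/2}$. This function is positive, because the series for $f_{-1/2}$ has nonnegative coefficients.

Define $u:=\kappa U_{1/2}$ for $\vartheta<\vartheta_0$ and $u:=0$ elsewhere. Then $u$ is homogeneous of degree one under the dilations $\delta_r$, it has bounded horizontal gradient, and $\Omega(u)=\{\tau>s\cot\vartheta_0\}$. On the free boundary, where $s>0$,
$$|\nabla u|^2=\frac{\kappa^2}a\sin\vartheta_0\,f_{1/2}'(\vartheta_0)^2 ,$$
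which equals $1$ for a suitable $\kappa>0$. Thus $u$ satisfies (a)--(c) in Theorem \ref{global}, and it is a global minimizer.

Finally, $|\nabla(\tau-s\cot\vartheta_0)|^2=s/(a\sin^2\vartheta_0)$. So the characteristic set is $\{s=\tau=0\}$, which is the origin in the first case and the $y$-axis in the second.
\end{proof}

For $a=1$, the function $f_{1/2}$ is the Legendre function $P_{1/2}(\cos\vartheta)$, and $\vartheta_0$ is the angle that appears in Taylor's cone \cite{T}.

\end{document}
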